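\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\cR}{\mathcal R}
\newcommand{\Pz}{\mathbb P_{\neq0}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Almost Lipschitz admissible solutions of the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
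\keywords{Euler equations; Convex integration; Admissible solutions; Weak-strong uniqueness; $h$-principle.}
\subjclass[2020]{35A02, 35D30, 35Q31.}

\begin{abstract}
A solution of the incompressible Euler equations in $L^1_t\mathrm{Lip}_x$ is unique among admissible solutions. We prove that in dimension $d\ge3$ the $h$-principle for admissible solutions holds all the way up to this threshold. For every $\gamma<1$, the solutions in $L^1_tC^\gamma_x$ with non-increasing energy are dense among all $C_tL^2_x$ solutions with non-increasing energy, and the same holds for constant energy. Every datum for which uniqueness fails has infinitely many admissible solutions with this regularity, locally in time after the failure. Every smooth datum has an arbitrarily $C^\gamma$-small perturbation from which infinitely many such solutions exist globally. The solutions can be taken in $C_tC^\beta_x$ whenever $\beta<1/3$ and $2\beta+\gamma<1$, a range which is optimal up to its boundary. The proof stores the unresolved energy in single-phase waves that solve the equations to high order, except during rare and short intervals.
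\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The threshold of weak-strong uniqueness}
This paper concerns the incompressible Euler equations
\begin{equation}\label{euler}
\partial_tu+\div(u\otimes u)+\nabla p=0,\qquad \div u=0,\qquad u(0)=v_0,
\end{equation}
on $\T^d=\R^d/\Z^d$. Throughout, $d\ge3$ and all data are divergence free. A weak solution $u\in C_w([0,\infty);L^2)$ is \emph{admissible} if $\|u(t)\|_{L^2}\le\|v_0\|_{L^2}$ for all $t$. We call $\|u(t)\|_{L^2}^2$ the energy. The basic positive results are the following.

\begin{theorem}[Existence and weak-strong uniqueness]\label{thm-known}
\leavevmode
\begin{enumerate}
\item[(i)] {\rm(Demmel--Wiedemann \cite{DW})} Every $v_0\in L^2$ has a global admissible solution.
\item[(ii)] {\rm(Lions \cite{Lions}; see \cite{DLS10})} If \eqref{euler} has a solution in $C([0,T];L^2)\cap L^1([0,T];\mathrm{Lip})$, then every admissible solution coincides with it on $[0,T]$.
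\end{enumerate}
\end{theorem}

Admissible solutions are in general not unique \cite{DLS10}. Cheskidov, Zeng and Zhang \cite{CZZ} recently showed that $\mathrm{Lip}$ cannot be replaced by $C^\gamma$, $\gamma<1$, in (ii). They gave a class of steady $C^\gamma$ data, including lacunary shear flows, that have infinitely many admissible solutions. Armegioiu \cite{Arm} then characterized all steady data with this property. The competing solutions in these works are obtained in $C_tL^2_x$, or are bounded, so they are far from the class in (ii).

In the H\"older scale, convex integration with control of the energy has so far stopped at Onsager's exponent $1/3$. See Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}, following Isett \cite{Isett}, and Daneri, Runa and Sz\'ekelyhidi \cite{DRS} for the Cauchy problem. This leaves open whether admissible solutions in $L^1_tC^\gamma_x$, $1/3<\gamma<1$, behave like classical solutions or like general weak ones. We show that they are as flexible as general weak solutions.

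Our first result concerns the model datum of \cite{CZZ}.

\begin{theorem}[Non-uniqueness and dissipation just below the Lions class]\label{thm-shear}
Let $0<\alpha,\gamma<1$ and
\[
v_0(x)=\sum_{j\ge1}2^{-\alpha j}\cos(2\pi2^jx_1)\,\be_d .
\]
There are continuous global weak solutions $u^{(s)}$, $0\le s\le\frac12$, of \eqref{euler} that have non-increasing energy and belong to $L^1([0,T];C^\gamma)$ for every $T>0$. No two of them agree on any interval $[0,T]$. The solution $u^{(0)}$ conserves energy, while $\|u^{(s)}(t)\|_{L^2}<\|v_0\|_{L^2}$ for all $s,t>0$.
\end{theorem}

The next two results assume no structure on the datum. From now on we fix exponents
\begin{equation}\label{range}
0<\beta<\tfrac13,\qquad 0<\gamma<1-2\beta .
\end{equation}
Every $\gamma<1$ is allowed if $\beta$ is small. For an interval $J$ put
\[
X(J):=C(J;C^\beta(\T^d))\cap L^1_{\rm loc}(J;C^\gamma(\T^d)),
\]
where $L^1_{\rm loc}$ refers to all compact subintervals of $J$.

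\begin{theorem}[Global solutions near every smooth datum]\label{thm-global}
Let $v_0\in C^\infty(\T^d)$ and $\delta,T>0$. There is a lacunary shear flow
\[
h=\sum_{q\ge0}h_q\sin(2\pi\Lambda_qx_1)\,\be_2,\qquad \|h\|_{C^\gamma}<\delta,
\]
such that the datum $v_0+h$ has infinitely many weak solutions in $X([0,\infty))$ with constant energy. It also has infinitely many whose energy is non-increasing and not constant. The members of each family are pairwise distinct at time $T$.
\end{theorem}

For $v_0\in L^2$, let $T_*(v_0)\in[0,\infty]$ be the infimum of the times at which two global admissible solutions differ.

\begin{theorem}[All wild data]\label{thm-wild}
Let $v_0\in L^2$ and $T_*=T_*(v_0)<\infty$. Then \eqref{euler} has infinitely many admissible solutions in $X((T_*,\infty))$ with energy $\|v_0\|_{L^2}^2$ for all $t>T_*$. It also has infinitely many in $X((T_*,\infty))$ whose energy on $(T_*,\infty)$ is non-increasing and not constant. If $T_*=0$, all these solutions belong to $C([0,\infty);L^2)$.
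\end{theorem}

\subsection{General result: an $h$-principle up to the Lipschitz class}

\begin{definition}
A \emph{strict subsolution} on an interval $J$ is a smooth pair $(\bar v,\Sigma)$ on $J\times\T^d$, with $\Sigma$ symmetric and positive definite, such that for some pressure
\[
\partial_t\bar v+\div(\bar v\otimes\bar v+\Sigma)+\nabla p=0,\qquad\div\bar v=0 .
\]
Its energy is $e(t)=\int_{\T^d}(|\bar v|^2+\operatorname{tr}\Sigma)\,dx$.
\end{definition}

\begin{theorem}[$h$-principle]\label{thm-h}
Let $(\bar v,\Sigma)$ be a strict subsolution with non-increasing energy $e$ on an interval $J$, and let $\delta:J\to(0,\infty)$ be continuous. There is a weak solution $u\in X(J)$ of the Euler equations with non-increasing energy such that
\[
\|u(t)-\bar v(t)\|_{H^{-1}}+\big|\|u(t)\|_{L^2}^2-e(t)\big|\le\delta(t),\qquad t\in J .
\]
If $e$ is constant, then $\|u(t)\|_{L^2}^2=e$ for all $t\in J$.
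\end{theorem}

\begin{corollary}[Density]\label{cor-dense}
Every weak solution $u\in C([0,T];L^2)$ with non-increasing energy is a limit in $C([0,T];L^2)$ of weak solutions in $X([0,T])$ with non-increasing energy. If $u$ conserves energy, these can be chosen to conserve energy.
\end{corollary}

\subsection{Comments on the results}

\paragraph{\bf $\bullet$ Optimality.}
By Theorem \ref{thm-known}(ii), Theorems \ref{thm-shear} and \ref{thm-global} are false with $\mathrm{Lip}$ in place of $C^\gamma$. Interpolation gives
\[
L^\infty_tC^\beta_x\cap L^1_tC^\gamma_x\subset L^3_tC^{(2\beta+\gamma)/3}_x .
\]
Hence energy is conserved if $\beta>1/3$ or $2\beta+\gamma>1$, by Constantin, E and Titi \cite{CET}. For solutions that lose energy, \eqref{range} is therefore optimal up to its boundary. Letting $\beta\uparrow1/3$, we obtain another proof that energy can be dissipated below Onsager's exponent.

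\medskip
\paragraph{\bf $\bullet$ Earlier work above the exponent $1/3$.}
Cheskidov and Luo \cite{CL} constructed weak solutions in $L^1_tC^\gamma_x$ by concentrating the perturbations in time. Their energy is only controlled in an integrated sense. Temporal concentration also appears in \cite{BDS,DH}, without monotonicity of the energy. Bulut, Huynh and Palasek \cite{BHP} pass $1/3$ with an external force. In the plane, the recent works \cite{Choi,Coi,HQSZ} prove unforced non-uniqueness with vorticity in $L^1\cap L^p$, which for $p>2$ gives velocities in $L^\infty_tC^{1-2/p}_x$. Those solutions are uniformly regular in time, conserve energy, and start from specially designed data.

\medskip
\paragraph{\bf $\bullet$ Global existence.}
Smooth three-dimensional flows can blow up; see \cite{ABC} and the work of OpenAI discussed there. At a blow-up the $L^1_t\mathrm{Lip}_x$ norm diverges. Theorem \ref{thm-global} shows that, after a $C^\gamma$-small change of the datum, the $L^1_tC^\gamma_x$ norm can stay finite on every bounded interval while energy is conserved.

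\medskip
\paragraph{\bf $\bullet$ What is not proved.}
We do not obtain the local energy inequality, and we do not decide whether these solutions are vanishing viscosity limits. The construction uses $d\ge3$. The solutions depend on $\gamma$, and Theorem \ref{thm-wild} makes no claim of integrability up to $T_*$.

\subsection{Main ideas of the proof}
The schemes of \cite{CL,DH} gain regularity by leaving the flow exact and smooth on most of the time axis. This is of no use here. By Theorem \ref{thm-known}(ii), a solution with non-increasing energy that is smooth at one time remains classical until the classical solution blows up. We therefore keep oscillations of every generation present at all times, and make their error very small at most times.

\medskip
\paragraph{\bf $\bullet$ Waves that solve the equation.}
At most times the perturbation is a single-phase wave with a mean corrector. We solve their coupled equations up to an arbitrarily high power of a small parameter. Large-amplitude single-phase waves were studied by Cheverry \cite{Che}; see also \cite{GXZ}. Treating different directions at different times, with a corrector for the mismatch, comes from \cite{CL} and Giri--Radu \cite{GR}. Absorbing errors repeatedly into the amplitudes goes back to K\"all\'en \cite{Kal}.

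\medskip
\paragraph{\bf $\bullet$ Switching at fixed energy.}
The direction of the wave has to change. We pass from one phase to the next through waves polarized orthogonally to both phase gradients. To leading order every intermediate field is a steady Euler flow, as for the Mikado flows of \cite{DS}. The energy therefore never leaves the wave, and a switch takes very little time.

\medskip
\paragraph{\bf $\bullet$ An energy gap that varies in time.}
A switch creates a sizeable stress, and the next step needs energy to remove it. We let the energy gap grow exponentially just before each switch and decay just after it. The gap is thus always positive, and it is tiny outside a small set of times.

\section{The convex integration scheme}

We iterate on the Euler--Reynolds system
\begin{equation}\label{ER}
\partial_tv+\div(v\otimes v)+\nabla p=\div R,\qquad\div v=0,
\end{equation}
where $R$ is symmetric and $(\div R)_i=\partial_jR_{ij}$. Dots denote time derivatives, and $\|\cdot\|_0$ is the supremum norm. We use the inverse divergence $\cR$ of \cite{DLS13}. It is a Fourier multiplier, homogeneous of degree $-1$, such that $\cR f$ is symmetric and $\div\cR f$ equals $f$ minus its mean.

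\subsection{Parameters}
By \eqref{range}, $\frac\beta{1-\beta}<\min\{\frac12,\frac{1-\gamma}{1+\gamma}\}$. Take large integers $L,P$ with a fixed ratio $P/L$ strictly between these two numbers, and then $b\in(1,2)$ close to $1$. This gives
\begin{equation}\label{par1}
L\ge2P+3,\qquad P(1-\beta)>(L+2)b\beta,\qquad L-3-P(1+\gamma)>(L+2)b\gamma .
\end{equation}
In particular $b\gamma<1$. Let $K$ be any integer with
\begin{equation}\label{par2}
K>P,\qquad K(1-\gamma)>(L+2)b\gamma,
\end{equation}
and put $n=2K+2$. A small constant $\eta=\eta(d)\in(0,1)$ is fixed in Lemma \ref{lem-solve}, and a large constant $S_*$ is fixed last. Implicit constants may depend on $d,\beta,\gamma,L,P,b,K$ and the number of derivatives, but not on $S_*$.

\subsection{Inductive hypotheses}

\begin{definition}\label{def-state}
Let $I$ be a compact interval. A \emph{rate} is a function $S:I\to[S_*,\infty)$ such that $1/S$ is $1$-Lipschitz and $1/S\le|I|$.

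A \emph{state} with rate $S$ is a triple $(v,R,e)$ with the following properties. The pair $(v,R)$ solves \eqref{ER}, $v$ is continuous, $v$, $R$ and all their spatial derivatives are bounded, and $e:I\to\R$ is Lipschitz. The quantities
\[
a(t):=\big(e(t)-\|v(t)\|_{L^2}^2\big)^{1/2},\qquad\lambda(t):=S(t)/a(t)
\]
are positive, and for almost every $t$
\begin{align}
&S^{-K}\le a\le S,\qquad|\dot e|\le Sa^2,\label{ind1}\\
&\|\nabla^Nv\|_0\le a\lambda^N,\qquad1\le N\le n,\label{ind2}\\
&\|\nabla^NR\|_0\le\eta a^2\lambda^N,\qquad0\le N\le n.\label{ind3}
\end{align}
\end{definition}

No time derivative of $R$ is involved. To a state we attach the functions of time
\[
\ve:=S^{-\frac{b-1}{L+2}},\qquad\Lambda:=\lceil\ve^{-L-1}\lambda\rceil,\qquad\Theta^\alpha:=a^{1-\alpha}S^{b\alpha}\quad(\alpha\in\{0,\beta,\gamma\}).
\]

\begin{proposition}[Main iterative estimates]\label{prop-main}
If $S_*$ is large enough, then for every state $(v,R,e)$ with rate $S$ there is a state $(v_+,R_+,e_+)$ with rate $S_+=S^b=\ve^{-L-2}S$ such that the following hold.
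\begin{enumerate}
\item[(i)] At every time, $a_+\le a/2$, $|e_+-e|\le a^2$, and $\|v_+-v\|_{C^\alpha}\lesssim\Theta^\alpha$ for $\alpha\in\{0,\beta,\gamma\}$.
\item[(ii)] $\Theta^\beta_+\le\frac12\Theta^\beta$ on $I$, and $\int_I\Theta^\gamma_+\,dt\le\frac12\int_I\Theta^\gamma\,dt$.
\item[(iii)] If $e$ is non-increasing, so is $e_+$.
\item[(iv)] At both endpoints of $I$,
\[
e_+=e,\qquad v_+=v+\sqrt{2(1-\ve^{2K})}\,a\sin(2\pi\Lambda x_1)\be_2,\qquad\Theta_+^\gamma\le\tfrac12\Theta^\gamma .
\]
\end{enumerate}
\end{proposition}

We prove this in Sections \ref{sec-vel}--\ref{sec-energy}.

\subsection{Passage to the limit}

\begin{corollary}\label{cor-limit}
Let $(v,R,e)$ be a state on $I$ with $e$ non-increasing. There is a weak solution $u\in X(I)$ with non-increasing energy such that
\[
\|u-v\|_0\lesssim a,\qquad\big|\|u\|_{L^2}^2-e\big|\le2a^2,\qquad\int_I\|u-v\|_{C^\gamma}\,dt\lesssim\int_I\Theta^\gamma\,dt .
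\]
At an endpoint $t$ of $I$ we have $\|u(t)\|_{L^2}^2=e(t)$. Moreover $u(t)-v(t)$ is a lacunary shear flow determined by $v(t)$, $e(t)$ and $S(t)$ alone, and its $C^\gamma$ norm is $\lesssim\Theta^\gamma(t)$.
\end{corollary}

\begin{proof}
Iterate Proposition \ref{prop-main} to get states $(v_q,R_q,e_q)$. By (i) and (ii), $v_q$ converges in $C(I;C^\beta)\cap L^1(I;C^\gamma)$ to some $u$. Since $a_q\le2^{-q}a$, \eqref{ind3} gives $R_q\to0$ uniformly, so $u$ is a weak solution. Also $\|u\|_{L^2}^2=\lim e_q$, which is non-increasing by (iii). The estimates follow by summing geometric series, and the statement at the endpoints follows from (iv).
\end{proof}

In particular, $u$ conserves energy if $e$ is constant.

\begin{remark}\label{rem-glue}
Let an interval $J$ be a locally finite union of compact intervals with disjoint interiors. Suppose that $S$ is continuous on $J$ and that $(v,R,e)$ is a state with rate $S$ on each piece. The solutions given by Corollary \ref{cor-limit} agree at common endpoints, so they form one weak solution in $X(J)$.
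\end{remark}

\section{Velocity fields}\label{sec-vel}

\subsection{Reduction to one cycle}
The identity $\frac d{dt}\|v\|_{L^2}^2=-2\int R:\nabla v$ and \eqref{ind1}--\eqref{ind3} give $|\dot a|\lesssim Sa$. We also have $|\dot S|\le S^2$. Since $\int_IS\ve^{-2}dt\ge1$, we can cut $I$ into finitely many intervals, called \emph{cycles}, on each of which $\int S\ve^{-2}dt\in[1,2]$. On a cycle, $S$, $a$ and $\ve$ are constant up to factors $1+O(\ve^2)$. It suffices to construct $(v_+,R_+,e_+)$ on each cycle so that (iv) holds at both of its ends, because the pieces then fit together continuously.

Fix a cycle and move its left end to $t=0$. From now on $\ve$ is the value at $t=0$, and $\ve(t)$ is the function. By the choice of $S_*$, $\ve$ is as small as we wish. We take $\ve/\lambda(0)$, $\ve/S(0)$ and $a(0)$ as units of length, time and velocity, which preserves \eqref{ER}. The cycle becomes $[0,\tau]$, the torus has side $\ell$, and the energy becomes the spatial average $\av{|v|^2}$. Put $M=\ve^{-L}$. In these units
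\begin{equation}\label{scaled}
\begin{gathered}
\tau\simeq\ve,\qquad\ve^{-1}\le\ell\le\ve^{-C},\qquad a=1+O(\ve^2),\qquad|\dot a|+|\dot e|\lesssim\ve,\qquad S_+\simeq M/\ve,\\
\|\nabla^Nv\|_0\le2\ve^N\quad(1\le N\le n),\qquad\|\nabla^NR\|_0\le2\eta\ve^N\quad(0\le N\le n).
\end{gathered}
\end{equation}
There is no useful bound on $v$ itself, and we shall not need one.

Let $\|\cdot\|_N$ be the $C^N$ norm in all variables except time. Unless a time is displayed, we take the supremum over the cycle. Let $\tilde v,\tilde R$ be obtained from $v,R$ by a fixed smooth, compactly supported, radial Fourier cutoff in $x$ that equals $1$ near the origin. Its kernel has vanishing moments. Taylor's formula and \eqref{scaled} therefore give, for all $N$,
\begin{equation}\label{moll}
\|v-\tilde v\|_n+\|R-\tilde R\|_n\lesssim\ve^n,\qquad\|\nabla\tilde v\|_N\lesssim\ve,\qquad\|\tilde R\|_N\lesssim1,\qquad\|\tilde R\|_0\le C_d\,\eta .
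\end{equation}

Write $\tilde D_t=\partial_t+\tilde v\cdot\nabla$, and let $X_t$ be the flow of $\tilde v$ starting at $t=0$. The usual transport estimate reads
\begin{equation}\label{transport}
\|f\|_N\lesssim\|f(t_0)\|_N+\ve\|\tilde D_tf\|_N,\qquad t_0\in[0,\tau].
\end{equation}
It holds as well for any other velocity whose gradient is bounded in $C^N$. If $\mathcal T$ is a multiplier that is smooth away from the origin and homogeneous of degree $0$, then
\begin{equation}\label{CZ}
\|\mathcal Tf\|_N\lesssim|\log\ve|\,\|f\|_{N+1},\qquad\|\cR f\|_N\lesssim\ell\|f\|_N .
\end{equation}
Both bounds follow by summing over dyadic frequency blocks. The lowest block has frequency about $1/\ell$, and $O(\log\ell)$ blocks lie below frequency $1$.

\subsection{Switching intervals and the energy gap}
Fix, depending only on $d$, a list of pairs $(k_i,\sigma_i)$, $0\le i\le m$, with these properties:
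\begin{itemize}
\item $k_i$ is a coordinate vector, $\sigma_i\perp k_i$ is a unit vector, and $k_{i-1}\ne k_i$;
\item $(k_0,\sigma_0)=(k_m,\sigma_m)=(\be_1,\be_2)$;
\item there are linear forms $\Gamma_i$ with $G=\sum_{0<i<m}\Gamma_i(G)\,\sigma_i\otimes\sigma_i$ for all symmetric $G$.
\end{itemize}
To get such a list, let $\sigma_i$ run through the vectors $\be_j$ and $(\be_j+\be_l)/\sqrt2$, $j<l$. Each is orthogonal to a coordinate vector because $d\ge3$. Then insert an extra pair wherever two consecutive $k_i$ coincide. For $1\le i\le m$, let $l_i$ be a coordinate vector different from $k_{i-1}$ and $k_i$.

For $1\le i\le m$, let $B_i$ be the interval centered at $i\tau/(m+1)$ of length
\[
\tau_B:=\ve^{L-2P-1}\le\ve^2,
\]
and let $B=\bigcup_iB_i$. Let $e_+$ equal $e(0)$ before $B_1$, equal $e(\tau)$ after $B_1$, and be affine on $B_1$. Then (iii) holds, and
\begin{equation}\label{eplus}
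|e_+-e|\lesssim\ve^2,\qquad|\dot e_+|\lesssim\ve^2\tau_B^{-1}1_B .
\end{equation}
Our target for $a_+$ is
\begin{equation}\label{def-r}
r(t):=\max\big\{\ve(t)^Ka(t),\ \ve^P\exp(-\operatorname{dist}(t,B)/\tau_B)\big\}.
\end{equation}
The first term is the larger one at $t=0$ and $t=\tau$. More generally, it is the larger one outside a set of measure $\lesssim\tau_B|\log\ve|\lesssim\ve^{L-2P-3}\tau$. We also have $r=\ve^P$ on $B$, and
\begin{equation}\label{r-est}
r\le\ve^P,\qquad\ve^n\lesssim\ve^2r^2,\qquad|\dot r|\le r/\tau_B,\qquad\tau_B^{-1}=\ve M\ve^{2P}.
\end{equation}

\subsection{Velocity perturbations}
A \emph{profile} is a function $f(t,x,\theta)$ with $\theta=(\theta_0,\dots,\theta_m)\in(\R/2\pi\Z)^{m+1}$. We write $[f]$ for its average in $\theta$, $\Pz f=f-[f]$, and $\av f$ for its average in $(x,\theta)$.

The perturbation is built from an unknown
\[
Y=(G,H_0,\dots,H_m).
\]
Here $G(t,x)$ is a symmetric matrix field, and $H_i(t,x,\theta_i)$ is a vector profile with $[H_i]=0$. All of them are smooth in $(x,\theta)$ and bounded and measurable in $t$.

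\medskip
\paragraph{\bf Amplitudes and mean corrector.}
Choose Lipschitz weights $c_0,c_1',c_1'',c_1,\dots,c_m',c_m'',c_m$ on $[0,\tau]$, listed in this order, as follows. Outside $B$ exactly one weight is nonzero, and it equals $1$. It is $c_0$ before $B_1$, and $c_i$ on the component that follows $B_i$. Split $B_i$ into three equal parts, which correspond to the pairs
\[
(c_{i-1},c_i'),\qquad(c_i',c_i''),\qquad(c_i'',c_i).
\]
On each part, its pair moves from $(1,0)$ to $(0,1)$ along a quarter of the unit circle at constant speed, and all other weights vanish. The squares of the weights always sum to $1$. Put $\tau_i=\int_0^\tau c_i^2\,dt\ge\tau/(m+2)$.

Let $G^\circ=G-\tilde R-\av{G-\tilde R}$. Set $g_0=g_m=0$ and
\[
g_i(t,X_t(y))=\frac1{\tau_i}\,\Gamma_i\Big(\int_0^\tau G^\circ(s,X_s(y))\,ds\Big),\qquad0<i<m .
\]
Then $\tilde D_tg_i=0$ and $\av{g_i}=0$. Define a symmetric matrix field $Z$ by
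\begin{equation}\label{def-Z}
\tilde D_tZ=G^\circ-\sum_ic_i^2g_i\,\sigma_i\otimes\sigma_i,\qquad Z(0)=0 .
\end{equation}
Integrating along trajectories shows that $Z(\tau)=0$. The mean corrector is the divergence-free field
\[
z=\div Z-\nabla\varpi,\qquad\varpi=\Delta^{-1}\div\div Z .
\]
We have $z=\div A$, where $A_{kj}=\Delta^{-1}(\partial_jz_k-\partial_kz_j)$ is skew. Commuting $\tilde D_t$ with derivatives and using $\div\tilde v=0$, we find
\[
(\tilde D_tz+z\cdot\nabla\tilde v)_i=\partial_j(\tilde D_tZ)_{ij}-\partial_i\tilde D_t\varpi+\partial_j\big(-Z_{ik}\partial_k\tilde v_j+\varpi\,\partial_i\tilde v_j+A_{kj}\partial_k\tilde v_i\big).
\]
Let $\mathcal LZ$ be $\cR\div$ applied to the matrix in the last bracket. Then
\begin{equation}\label{eq-z}
\tilde D_tz+z\cdot\nabla\tilde v=\div(\tilde D_tZ+\mathcal LZ)-\nabla\tilde D_t\varpi .
\end{equation}
The maps $Z\mapsto\varpi$, $Z\mapsto A$ and $\cR\div$ are multipliers of degree $0$. By \eqref{CZ},
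\begin{equation}\label{est-z}
\|z\|_N+\|\mathcal LZ\|_N\lesssim|\log\ve|^2\|Z\|_{N+2}.
\end{equation}

\medskip
\paragraph{\bf Phases.}
Put $V=\tilde v+z$ and $D_t=\partial_t+V\cdot\nabla$. Let $t_i=0$ for $i<m$, and $t_m=\tau$. Define
\[
D_t\phi_i=0,\qquad\phi_i(t_i,x)=k_i\cdot x,\qquad\xi_i=\nabla\phi_i,\qquad M_i=2\pi\Lambda(t_i)/\ell\simeq M,
\]
where $\Lambda(t_i)$ is the integer defined before rescaling. For a profile $f$ let
\[
f^\sharp(t,x)=f(t,x,M_0\phi_0,\dots,M_m\phi_m),\qquad\nabla^\sharp=\nabla+\sum_iM_i\xi_i\,\partial_{\theta_i}.
\]
On profiles, $\nabla$, $\div$ and $D_t$ act at fixed $\theta$, and $\div^\sharp$ is the divergence formed with $\nabla^\sharp$. The function $f^\sharp$ is periodic, and
\[
\nabla f^\sharp=(\nabla^\sharp f)^\sharp,\qquad D_tf^\sharp=(D_tf)^\sharp .
\]
The components of $\nabla^\sharp$ commute, because the $\xi_i$ are gradients.

\medskip
\paragraph{\bf Waves.}
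Let $\Pi_i$ be the orthogonal projection onto $\xi_i^\perp$. For a vector profile $U(t,x,\theta_i)$ with $[U]=0$, put
\begin{equation}\label{def-C}
\Omega=\frac{\partial_{\theta_i}^{-1}U\otimes\xi_i-\xi_i\otimes\partial_{\theta_i}^{-1}U}{|\xi_i|^2},\qquad
\mathcal C_iU:=\frac1{M_i}\div^\sharp\Omega=\Pi_iU+\frac1{M_i}\div\Omega,
\end{equation}
where the primitive has zero mean. Since $\Omega$ is skew, $\div^\sharp\mathcal C_iU=0$. The main waves are
\[
W_i=\mathcal C_iU_i,\qquad U_i=\sqrt{2(1+g_i)}\,\sin\theta_i\,\sigma_i+U_i^1,\qquad\tilde D_tU_i^1=H_i,\quad U_i^1(t_i)=0 .
\]
Let $\nu_i$ be the orthogonal projection of $l_i$ onto $\{\xi_{i-1},\xi_i\}^\perp$. The switching waves are
\[
W_i'=\mathcal C_{i-1}(\sqrt2\cos\theta_{i-1}\,\nu_i),\qquad W_i''=\mathcal C_i(\sqrt2\cos\theta_i\,\nu_i).
\]
The full profile is
\[
W=\sum_{i=0}^mc_iW_i+\sum_{i=1}^m(c_i'W_i'+c_i''W_i'').
\]
At each time, $W$ depends on one angle or on two consecutive angles. Its terms of the form $\Pi_iU$ are orthogonal to $\xi_j$ for every angle $\theta_j$ on which $W$ depends at that time. Hence the factors $M_j$ in
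\begin{equation}\label{nonlin}
W\cdot\nabla^\sharp W=W\cdot\nabla W+\sum_j(M_j\,\xi_j\cdot W)\,\partial_{\theta_j}W
\end{equation}
only multiply terms of the form $M_i^{-1}\div\Omega$. The same is true for each $W_i$ separately.

Finally, define $\chi(t)>0$ by
\begin{equation}\label{def-chi}
\chi^2\av{|W|^2}=e_+-r^2-\av{|v+z|^2},
\end{equation}
and set
\[
w=\chi W^\sharp,\qquad v_+=v+z+w,\qquad Q=\chi^2[W\otimes W].
\]
The field $w$ is divergence free and has zero mean.

At $t=0$ and $t=\tau$ we have $z=0$ and $e_+=e$. At these times $W=\sqrt2\sin\theta_i\,\be_2$ with $i=0$ and $i=m$, respectively, and $\phi_i=x_1$. Hence $\chi^2=(1-\ve(t)^{2K})a(t)^2$ there. This gives the two identities in Proposition \ref{prop-main}(iv), whatever the choice of $Y$.

\subsection{Solving the profile equations}
Let $W^0$ be obtained from $W$ by replacing $W_i$, $W_i'$ and $W_i''$ with
\[
\sqrt{2(1+g_i)}\,\sin\theta_i\,\sigma_i,\qquad\sqrt2\cos\theta_{i-1}\,l_i,\qquad\sqrt2\cos\theta_i\,l_i,
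\]
respectively. Waves that are present at the same time are orthogonal in $\theta$. Therefore
\begin{equation}\label{W0}
[W^0\otimes W^0]=\sum_ic_i^2g_i\,\sigma_i\otimes\sigma_i+(\text{a matrix independent of }x),\qquad\av{|W^0|^2}=1 .
\end{equation}
With the pressure profiles $p_i=M_i^{-1}|\xi_i|^{-2}\partial_{\theta_i}^{-1}(\xi_i\cdot H_i)$, define
\begin{align}
\mathcal N&=\mathcal LZ+z\otimes z+Q-[W^0\otimes W^0],\label{def-N}\\
\mathcal E_i&=D_tW_i+W_i\cdot\nabla V+\chi\,\Pz(W_i\cdot\nabla^\sharp W_i)+\nabla^\sharp p_i .\label{def-E}
\end{align}
We want $G+\mathcal N$ and all the $\mathcal E_i$ to vanish. These equations lose derivatives, but they can be solved to any finite order.

\begin{lemma}\label{lem-solve}
Fix $N$. If $\eta$ is small in terms of $d$, and $\ve$ is small enough, there is a $Y$ for which all the objects above are well defined and
\begin{gather}
\|G+\mathcal N\|_N+\sum_i\|\mathcal E_i\|_N\lesssim\ve^n,\label{flat}\\
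\|z\|_N+\|\xi_i-k_i\|_N+|\chi-1|+|\av{|W|^2}-1|\lesssim\ve^{1/2},\label{small}\\
\|W\|_N+\|W\cdot\nabla^\sharp W\|_N\lesssim1,\qquad\|D_tW\|_N\lesssim\tau_B^{-1}.\label{bounded}
\end{gather}
The potentials $\Omega$ of all the waves satisfy $\|\Omega\|_N\lesssim1$.
\end{lemma}

\begin{proof}
Put $\tn Y_j=\|G\|_j+\ve^{1/2}\sum_i\|H_i\|_j$. We say that a quantity $f(Y)$ \emph{has size} $\kappa$ if there is an integer $s$, independent of $\ve$, such that for every $j$
\[
\|f(Y)\|_j\lesssim\kappa,\qquad\|f(Y)-f(Y')\|_j\lesssim\kappa\,\tn{Y-Y'}_{j+s}
\]
whenever $\tn Y_{j+s},\tn{Y'}_{j+s}\le\ve^{1/4}$. Sizes multiply under products. They are preserved by $\nabla$, by $\partial_{\theta_i}^{\pm1}$ and by averages. Suppose that $f$ has size $\kappa\le1$ and takes values in a fixed closed ball about $0$ on which $\Psi$ is smooth. Then $\Psi(f)-\Psi(0)$ has size $\kappa$.

\smallskip
\emph{Step 1: amplitudes, corrector and phases.}
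By \eqref{moll} and \eqref{transport}, $G^\circ$ and $g_i$ have size $1$, and $|g_i|\le C_d(\eta+\ve^{1/4})$. We fix $\eta$ so that $|g_i|\le\frac12$ for small $\ve$. By \eqref{def-Z} and \eqref{transport}, $Z$ has size $\ve$. By \eqref{est-z}, each of $z$, $\mathcal LZ$ and $\nabla V$ has size $\ve^{1/2}$.

Next, $D_t\xi_i=-(\nabla V)^T\xi_i$ and $\xi_i(t_i)=k_i$. Apply the transport estimate to this equation and to the difference of two such equations. It shows that $\xi_i-k_i$ has size $\ve^{1/2}$. The same then holds for $\Pi_i-(\Id-k_i\otimes k_i)$ and for $\nu_i-l_i$.

\smallskip
\emph{Step 2: $\mathcal N$ has size $\ve^{1/2}$.}
By the definition of the norm, $H_i$ has size $\ve^{-1/2}$. Hence $U_i^1$ and $H_i/M_i$ have size $\ve^{1/2}$. By \eqref{def-C}, $W-W^0$ has size $\ve^{1/2}$, and so does $\av{|W|^2}-1$. The right side of \eqref{def-chi} equals
\[
a^2+(e_+-e)-r^2+2\av{\nabla v:Z}-\av{|z|^2},
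\]
which is $1$ plus a quantity of size $\ve^{1/2}$. Thus $\chi$ is well defined, and $\chi-1$ has size $\ve^{1/2}$. The claim follows from \eqref{def-N}.

\smallskip
\emph{Step 3: $\mathcal E_i-H_i$ has size $1$.}
We have $D_tU_i=H_i+z\cdot\nabla U_i$. The derivative $D_t\xi_i$ has size $1$, and the commutator of $D_t$ with $\div$ involves only $\nabla V$. So \eqref{def-C} shows that $D_tW_i-\Pi_iH_i$ has size $1$, since $H_i$ appears there only through $U_i^1$ and $H_i/M_i$. Likewise
\[
\nabla^\sharp p_i-(\Id-\Pi_i)H_i=\nabla p_i
\]
has size $1$. The other two terms of \eqref{def-E} have size $1$, the nonlinear one by \eqref{nonlin}.

\smallskip
\emph{Step 4: iteration.}
The field $\mathcal N$ is symmetric. The profile $\mathcal E_i$ depends only on $(t,x,\theta_i)$, and $[\mathcal E_i]=0$. So we may define
\[
\mathcal G(Y)=(-\mathcal N,\ H_0-\mathcal E_0,\dots,H_m-\mathcal E_m).
\]
By Steps 2 and 3, whenever $\tn Y_{j+s},\tn{Y'}_{j+s}\le\ve^{1/4}$ we have
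\[
\tn{\mathcal G(Y)}_j\lesssim\ve^{1/2},\qquad\tn{\mathcal G(Y)-\mathcal G(Y')}_j\lesssim\ve^{1/2}\tn{Y-Y'}_{j+s}.
\]
Let $Y_0=0$ and $Y_{l+1}=\mathcal G(Y_l)$ for $0\le l\le2n$. Only finitely many orders $j$ are involved. For small $\ve$, induction on $l$ gives at these orders
\[
\tn{Y_l}_j\le C\ve^{1/2}\le\ve^{1/4},\qquad\tn{Y_{l+1}-Y_l}_j\lesssim\ve^{(l+1)/2}.
\]
Take $Y=Y_{2n}$. Since $Y-\mathcal G(Y)=(G+\mathcal N,\mathcal E_0,\dots,\mathcal E_m)$, we obtain \eqref{flat}.

The bounds \eqref{small} and the bounds on $W$ and $\Omega$ come from Steps 1 and 2. The bound on $W\cdot\nabla^\sharp W$ comes from \eqref{nonlin}. Finally $\|H_i\|_j\lesssim1$ for this $Y$, so the material derivative of each wave is bounded. The weights have derivatives $O(\tau_B^{-1})$, which gives the last bound in \eqref{bounded}.
\end{proof}

From now on $Y$ is given by Lemma \ref{lem-solve}, with $N$ larger than all the orders of differentiation used below.

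\section{Reynolds stress}

Since $v+z=V+(v-\tilde v)$, we can split
\begin{equation}\label{split}
\begin{aligned}
\partial_tv_++\div(v_+\otimes v_+)
={}&\partial_t(v+z)+\div\big((v+z)\otimes(v+z)+Q\big)\\
&+D_tw+w\cdot\nabla V+w\cdot\nabla w-\div Q\\
&+\div\big((v-\tilde v)\otimes w+w\otimes(v-\tilde v)\big).
\end{aligned}
\end{equation}
Up to gradients, we write the three lines as $\div R_{\rm mean}$, $\div R_{\rm osc}$ and $\div R_{\rm mol}$, and we let $R_+$ be the sum of these stresses. By \eqref{moll}, the last one satisfies $\|\nabla^NR_{\rm mol}\|_0\lesssim\ve^nM^N$ for $N\le n$.

\subsection{Mean error}
By \eqref{def-Z}, \eqref{W0} and \eqref{def-N},
\[
\tilde R+\tilde D_tZ+\mathcal LZ+z\otimes z+Q=G+\mathcal N+(\text{a matrix independent of }x).
\]
Together with \eqref{ER} and \eqref{eq-z}, this shows that we may take
\[
R_{\rm mean}=G+\mathcal N+(R-\tilde R)+(v-\tilde v)\otimes z+z\otimes(v-\tilde v).
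\]
By \eqref{moll} and \eqref{flat}, $\|R_{\rm mean}\|_n\lesssim\ve^n$. Testing the first line of \eqref{split} with $v+z$ gives
\begin{equation}\label{mean-energy}
\frac d{dt}\av{|v+z|^2}=2\av{(Q-R_{\rm mean}):\nabla(v+z)}=2\av{Q:\nabla V}+O(\ve^n).
\end{equation}

\subsection{Oscillation error}
The first lemma is a standard non-stationary phase estimate. We prove it because the torus is large.

\begin{lemma}\label{lem-osc}
There is an $N_0$, depending only on the parameters, with the following property. Fix a time, and let $F$ be a vector profile that depends on at most two consecutive angles and has $[F]=0$. Then
\[
|\av{F^\sharp}|\lesssim M^{-n}\|F\|_{N_0}.
\]
Moreover there is a symmetric $E$, depending linearly on $F$, with $\div E=F^\sharp-\av{F^\sharp}$ and
\[
\|\nabla^NE\|_0\lesssim M^{N-1}\|F\|_{N_0},\qquad0\le N\le n .
\]
\end{lemma}

\begin{proof}
Write $F=\sum_{\mu\ne0}F_\mu(x)\exp(\mathrm i\mu\cdot\theta)$ and $\zeta_\mu=\sum_j\mu_jM_j\xi_j$. Consecutive $k_j$ are orthogonal, so \eqref{small} gives $|\zeta_\mu|\simeq M|\mu|$. The derivatives of $\zeta_\mu$ are $O(M|\mu|)$. Put
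\[
TF=-\mathrm i\sum_{\mu\ne0}\Big(\frac{F_\mu\otimes\zeta_\mu+\zeta_\mu\otimes F_\mu}{|\zeta_\mu|^2}-\frac{(F_\mu\cdot\zeta_\mu)\,\zeta_\mu\otimes\zeta_\mu}{|\zeta_\mu|^4}\Big)\exp(\mathrm i\mu\cdot\theta).
\]
Then $F=\div^\sharp TF-\div TF$, $[TF]=0$ and $\|TF\|_N\lesssim M^{-1}\|F\|_{N+3}$. Repeat this with $-\div TF$ in place of $F$. After $j$ steps we have $F=\div^\sharp E_j+F_j$, where $E_j=O(M^{-1})$ is symmetric and $F_j=O(M^{-j})$, with a loss of $4j$ derivatives.

Since $\ell\le\ve^{-C}$, we can fix $j$, independently of $\ve$, so that $\ell M^{-j}\le M^{-n}$. Then $\av{F^\sharp}=\av{F_j^\sharp}$, and $E=E_j^\sharp+\cR F_j^\sharp$ has the required bounds by \eqref{CZ}.
\end{proof}

The second lemma expresses that, outside $B$, the wave and the mean flow conserve their total energy to high order.

\begin{lemma}\label{lem-chi}
We have $|\dot\chi|\lesssim\ve Mr^2$ almost everywhere on $[0,\tau]$.
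\end{lemma}

\begin{proof}
On $B$, differentiate \eqref{def-chi} and use \eqref{eplus}, \eqref{r-est}, \eqref{bounded} and \eqref{mean-energy}. This gives $|\dot\chi|\lesssim\tau_B^{-1}=\ve Mr^2$.

Outside $B$ we have $\dot e_+=0$ and $W=W_i$ for some $i$. Multiply \eqref{def-E} by $W_i$ and average in $(x,\theta)$. The nonlinear term and the pressure drop out, because $\div^\sharp W_i=0$ and $[W_i]=0$. By \eqref{flat},
\[
\chi^2\frac d{dt}\av{|W|^2}=-2\av{Q:\nabla V}+O(\ve^n).
\]
When we differentiate \eqref{def-chi}, this cancels the main term of \eqref{mean-energy}. What remains is
\[
2\chi\dot\chi\av{|W|^2}=-2r\dot r+O(\ve^n),
\]
and the claim follows from \eqref{r-est}.
\end{proof}

Since $\div^\sharp W=0$, we have $[W\cdot\nabla^\sharp W]=\div[W\otimes W]$. The second line of \eqref{split} is therefore $F^\sharp$, where
\[
F=\dot\chi W+\chi\big(D_tW+W\cdot\nabla V+\chi\,\Pz(W\cdot\nabla^\sharp W)\big),\qquad[F]=0 .
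\]
This line has zero spatial mean, because $w$ does. On $B$, \eqref{bounded} and Lemma \ref{lem-chi} give $\|F(t)\|_{N_0}\lesssim\ve Mr^2$. Outside $B$,
\[
F=\dot\chi W_i+\chi\mathcal E_i-\chi\nabla^\sharp p_i .
\]
The last term gives a gradient. The other two are $O(\ve Mr^2)$ by Lemma \ref{lem-chi}, \eqref{flat} and \eqref{r-est}. In both cases Lemma \ref{lem-osc} provides $R_{\rm osc}$. Adding the three stresses, we obtain
\begin{equation}\label{est-R}
\|\nabla^NR_+(t)\|_0\lesssim\ve\,r(t)^2M^N,\qquad0\le N\le n .
\end{equation}

\section{Energy and inductive estimates}\label{sec-energy}

\subsection{The new energy gap}
By \eqref{def-chi},
\[
e_+-\av{|v_+|^2}=r^2-2\av{(v-\tilde v)\cdot w}-2\av{V\cdot w}-\chi^2\av{(\Pz|W|^2)^\sharp}.
\]
The second term on the right is $O(\ve^n)$ by \eqref{moll}. In the third, $w$ is a combination of fields $M_i^{-1}\div\Omega^\sharp$. After an integration by parts, it becomes a combination of the averages $\av{(\nabla V:\Omega)^\sharp}$. Lemma \ref{lem-osc} bounds these, and also the last term, by $CM^{-n}$. By \eqref{r-est},
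\begin{equation}\label{gap}
a_+^2=r^2+O(\ve^n)=r^2\big(1+O(\ve^2)\big).
\end{equation}

\subsection{End of the proof of Proposition \ref{prop-main}}
For large $S_*$ the function $S_+=S^b$ is a rate. In the units of the cycle, $S_+\simeq M/\ve$ and $\lambda_+=S_+/a_+\gtrsim M/\ve$. Each of the following bounds has a spare factor $\ve$, which absorbs the implicit constant.

First, \eqref{est-R} and \eqref{gap} give \eqref{ind3} for $R_+$. Second, for $1\le N\le n$,
\[
\|\nabla^Nv_+\|_0\lesssim M^N\lesssim\ve S_+\lambda_+^{N-1}=\ve a_+\lambda_+^N,
\]
which gives \eqref{ind2}. Third, \eqref{eplus} and \eqref{r-est} give $|\dot e_+|\lesssim\ve S_+a_+^2$.

We now return to the original units. By \eqref{def-r} and \eqref{gap},
\[
\tfrac12\ve^Ka\le a_+\le2\ve^Pa .
\]
Hence $S_+^{-K}\le a_+\le a/2\le S_+$, and $(v_+,R_+,e_+)$ is a state with rate $S_+$. We have $\|v_+-v\|_0\lesssim a$ and $\|\nabla(v_+-v)\|_0\lesssim S^b$. Interpolation and \eqref{eplus} complete the proof of (i).

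Next,
\[
\Theta_+^\alpha/\Theta^\alpha\simeq(a_+/a)^{1-\alpha}\,\ve^{-(L+2)b\alpha}.
\]
For $\alpha=\beta$ this is $O(\ve^{P(1-\beta)-(L+2)b\beta})$, which is at most $\frac12$ by \eqref{par1}. For $\alpha=\gamma$, recall that $a_+\lesssim\ve^Ka$ outside a fraction $O(\ve^{L-2P-3})$ of the cycle. Since $\Theta^\gamma$ is constant on the cycle up to a factor $2$, the integrals over the cycle satisfy
\[
\int\Theta_+^\gamma\,dt\lesssim\ve^{-(L+2)b\gamma}\big(\ve^{K(1-\gamma)}+\ve^{L-2P-3}\ve^{P(1-\gamma)}\big)\int\Theta^\gamma\,dt .
\]
Both resulting powers of $\ve$ are positive by \eqref{par1} and \eqref{par2}. This proves (ii). At the ends of the cycle $a_+\lesssim\ve^Ka$, which gives the inequality in (iv). Property (iii) and the identities in (iv) were checked in Section \ref{sec-vel}. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm-shear}}
Choose $\beta$ so that \eqref{range} holds, and take $K\ge\alpha/(1-\alpha)$ in \eqref{par2}. As in \cite{CZZ}, we remove the high frequencies of $v_0$ with a cutoff that moves in time. Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For a small $c>0$ and $t>0$, put
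\begin{align*}
v&=\sum_{j\ge1}\zeta(c2^{(1-\alpha)j}t)\,2^{-\alpha j}\cos(2\pi2^jx_1)\,\be_d,\\
R&=\frac c{2\pi}\sum_{j\ge1}\zeta'(c2^{(1-\alpha)j}t)\,2^{-2\alpha j}\sin(2\pi2^jx_1)\,(\be_1\otimes\be_d+\be_d\otimes\be_1).
\end{align*}
This pair solves \eqref{ER}. Let $\mu(t)=\max\{1,(ct)^{-1/(1-\alpha)}\}$ and $D(t)=\|v_0\|_{L^2}^2-\|v(t)\|_{L^2}^2$. The function $D$ is non-decreasing. With constants depending on $\alpha$ but not on $c$,
\[
D\simeq\mu^{-2\alpha},\qquad|\dot D|\lesssim c\mu^{1-3\alpha},\qquad\|\nabla^Nv\|_0\lesssim\mu^{N-\alpha}\ \ (N\ge1),\qquad\|\nabla^NR\|_0\lesssim c\mu^{N-2\alpha}.
\]

For $0\le s\le\frac12$, set $e=\|v_0\|_{L^2}^2-sD$ and $S=S_0\mu^{1-\alpha}$, where $S_0$ is a constant. Then $a\simeq\mu^{-\alpha}$ and $\lambda\simeq S_0\mu$. Take $c$ small and then $S_0$ large. This makes $(v,R,e)$ a state with rate $S$ on every interval $[2^j,2^{j+1}]$, $j\in\Z$. Let $u^{(s)}\in X((0,\infty))$ be the solution given by Remark \ref{rem-glue}.

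Since $\|u^{(s)}-v\|_0\lesssim a\to0$ as $t\to0$, the solution attains $v_0$ uniformly. Both $\|v\|_{C^\gamma}$ and $\Theta^\gamma$ are $O(S^{b\gamma})=O(1+t^{-b\gamma})$, and $b\gamma<1$. Hence $u^{(s)}\in L^1([0,T];C^\gamma)$. Its energy is non-increasing and equals $\|v_0\|_{L^2}^2-sD(2^j)$ at the times $2^j$. This gives the remaining assertions. \qed

\subsection{Proofs of Theorem \ref{thm-h} and Corollary \ref{cor-dense}}
The next lemma is a version, localized in time, of \cite[Proposition 3.1]{DS}. It uses Mikado flows \cite[Lemma 2.3]{DS}. For $\Sigma$ in a given compact set of positive definite matrices, there is a smooth field $\mathsf W(\Sigma,y)$, $y\in\T^d$, with
\[
\div_y\mathsf W=0,\qquad\div_y(\mathsf W\otimes\mathsf W)=0,\qquad\int\mathsf W\,dy=0,\qquad\int\mathsf W\otimes\mathsf W\,dy=\Sigma .
\]
The construction in \cite{DS} uses finitely many disjoint periodic pipes, and it works in every dimension $d\ge3$.

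\begin{lemma}\label{lem-reduce}
Let $(\bar v,\Sigma)$ be a strict subsolution on $J$ with energy $e$, and let $\delta>0$ be continuous on $J$. There is a smooth solution $(v,R)$ of \eqref{ER} on $J$ such that $a^2=e-\|v\|_{L^2}^2$ is positive and
\[
\|R\|_0\le\eta a^2,\qquad\|v-\bar v\|_{H^{-1}}\le\delta,\qquad a\le\delta .
\]
Suppose that $J=[0,\infty)$ and that $\Sigma$ is independent of $x$ on $[0,t_1]$. Then we can also require $(v,R)=(\bar v,0)$ on $[0,t_1/2]$, provided we drop the bound $a\le\delta$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Choose a smooth $\rho(t)>0$ with $2d\rho\le\delta^2$ and $\Sigma_1:=\Sigma-\rho\,\Id>0$. Choose a locally finite smooth partition $\sum_j\zeta_j(t)^2=1$ with compact supports in $J$, such that supports with indices of equal parity are disjoint.

Let $v$ be smooth and divergence free, and fix $j$. Near the support of $\zeta_j$, let $\Phi$ be the inverse flow of $v$. Write $\mathsf W=\div_y\mathsf A$, with $\mathsf A$ skew and of zero mean. For a large integer $\mu$ set
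\[
w=\mu^{-1}\div\big(\zeta_j\nabla\Phi^{-1}\mathsf A(\nabla\Phi\,\Sigma_1\nabla\Phi^T,\mu\Phi)\nabla\Phi^{-T}\big).
\]
Then $\div w=0$ and $w=w^0+O(\mu^{-1})$, where $w^0=\zeta_j\nabla\Phi^{-1}\mathsf W(\nabla\Phi\,\Sigma_1\nabla\Phi^T,\mu\Phi)$. In the expression
\[
\partial_tw+\div(v\otimes w+w\otimes v+w^0\otimes w^0-\zeta_j^2\Sigma_1),
\]
the terms of order $\mu$ vanish. The expression is therefore bounded, and it tends weakly to $0$ as $\mu\to\infty$, uniformly in $t$. It has zero mean, and $\cR$ is compact from $L^\infty$ to $C^0$. Hence
\[
\partial_tw+\div(v\otimes w+w\otimes v+w\otimes w-\zeta_j^2\Sigma_1)=\div E_j,\qquad\|E_j\|_0\to0,
\]
with $E_j$ symmetric and supported in the support of $\zeta_j$. Also, uniformly in $t$,
\[
\|w\|_{H^{-1}}\to0,\qquad\|v+w\|_{L^2}^2-\|v\|_{L^2}^2\to\zeta_j^2\int\operatorname{tr}\Sigma_1\,dx .
\]

Starting from $\bar v$, add such a field for every even $j$, and then for every odd $j$. The result solves \eqref{ER} with $R=\sum_jE_j$. If the frequencies are large enough, then $|a^2-d\rho|\le\rho$, $\|R\|_0\le\eta\rho$ and $\|v-\bar v\|_{H^{-1}}\le\delta$.

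For the last assertion, take $\zeta_0=1$ on $[0,t_1/2]$ with support in $[0,t_1]$, and omit the step $j=0$. The leftover matrix $\zeta_0^2\Sigma_1$ has zero divergence, and omitting the step only increases $a^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-h}]
Apply Lemma \ref{lem-reduce} with a small multiple of $\min\{\delta,1\}$. Split $J$ into a locally finite family of compact intervals. We already have $\|R\|_0\le\eta a^2$. All the other inequalities in Definition \ref{def-state} hold as soon as $S\ge S_{\min}$, for some locally bounded function $S_{\min}$. Define
\begin{equation}\label{envelope}
\frac1{S(t)}=\inf_{s\in J}\Big(\frac1{S_{\min}(s)}+|t-s|\Big).
\end{equation}
This function is positive and $1$-Lipschitz, and $S\ge S_{\min}$. Corollary \ref{cor-limit} and Remark \ref{rem-glue} now give the solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dense}]
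Let $\rho>0$ be small. For $0<s<\rho T$ and $|y|<\rho$, the fields
\[
u_{s,y}(t,x)=(1-\rho)\,u((1-\rho)t+s,\,x+y)
\]
are weak solutions on $[0,T]$. Average $u_{s,y}$ and $u_{s,y}\otimes u_{s,y}$ against a smooth, compactly supported probability density in $(s,y)$. Call the results $\bar v$ and $F$. Then $(\bar v,\,F-\bar v\otimes\bar v+\rho\,\Id)$ is a strict subsolution. Its energy is non-increasing, and it is constant if the energy of $u$ is.

Apply Theorem \ref{thm-h} with $\delta=\rho$. We get solutions $u_\rho$ such that $u_\rho\to u$ in $C([0,T];H^{-1})$ and $\|u_\rho\|_{L^2}\to\|u\|_{L^2}$ uniformly in time. Since $u([0,T])$ is compact in $L^2$, it follows that $u_\rho\to u$ in $C([0,T];L^2)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-global} and \ref{thm-wild}}
We first produce strict subsolutions. Similar smoothing arguments appear in \cite{DW,Arm}.

\begin{lemma}\label{lem-smooth}
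Let $v\in C_w([t_0,\infty);L^2)$ be divergence free, and let $F\ge v\otimes v$ be a symmetric matrix field with $\partial_tv+\div F+\nabla p=0$. Suppose that
\[
\int\operatorname{tr}F\,dx\le E-g(t)\quad\text{for almost every }t,
\]
where $E$ is a constant and $g$ is positive and non-decreasing on $(t_0,\infty)$. Let $T>t_0$.

Then there are strict subsolutions $(\bar v_s,\Sigma_s)$, $0\le s\le s_0$, on $(t_0,\infty)$ such that the $\bar v_s(T)$ are pairwise distinct and $\bar v_s(t)\to v(t_0)$ in $H^{-1}$ as $t\downarrow t_0$. Their energy can be chosen to be the constant $E$. It can also be chosen to be non-increasing, equal to $E$ near $t_0$, and smaller than $E$ at time $T$.

Suppose in addition that $t_0=0$, and that $v$ is smooth and $F=v\otimes v$ on $[0,2t_1]$, where $0<2t_1<T$. Then we can arrange that $(\bar v_s,\Sigma_s)=(v,\,d^{-1}(E-\|v\|_{L^2}^2)\Id)$ on $[0,t_1]$.
\end{lemma}

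\begin{proof}
Let $\sum_j\zeta_j(t)=1$ be a locally finite smooth partition of unity with compact supports in $(t_0,\infty)$. Near the support of $\zeta_j$, let $(v_j,F_j)$ be a space-time mollification of $(v,F)$. For a smooth $\rho(t)>0$, put
\[
\bar v=\sum_j\zeta_jv_j,\qquad A=\cR\sum_j\dot\zeta_jv_j,\qquad\Sigma=\sum_j\zeta_jF_j-\bar v\otimes\bar v-A+(|A|^2+\rho^2)^{1/2}\Id .
\]
The mean of $v$ is constant in time, so $\div A=\sum_j\dot\zeta_jv_j$. By convexity, $\sum_j\zeta_jF_j\ge\bar v\otimes\bar v$. Thus $(\bar v,\Sigma)$ is a strict subsolution.

We have $v\in C_tH^{-1}_x$ and $\sum_j\dot\zeta_j=0$. By choosing the mollification scales small, we can therefore make $\|A\|_{L^2}+\|\bar v-v\|_{H^{-1}}$ smaller than any given positive continuous function of $t$. Take $\rho$ small as well. Then $\bar v(t)\to v(t_0)$ in $H^{-1}$, and the supremum of the energy over $[t,\infty)$ is smaller than $E$ for every $t>t_0$.

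Fix $T'\in(t_0,T)$. Choose $\psi\in C_c^\infty((T',\infty))$ with $\psi(T)=1$, and a smooth divergence-free field $\varphi(x)\not\equiv0$ of zero mean. For small $s$, the pair
\[
\bar v_s=\bar v+s\psi\varphi,\qquad\Sigma+\bar v\otimes\bar v-\bar v_s\otimes\bar v_s-s\dot\psi\,\cR\varphi
\]
is a strict subsolution with the same properties. Adding a nonnegative multiple of $\Id$ that depends only on $t$, we can raise its energy to $E$. We can also raise it to a smooth non-increasing function that equals $E$ up to time $T'$ and is slightly smaller at time $T$.

For the last assertion, take $T'=2t_1$. Let $\zeta_0=1$ on $[0,t_1]$ with support in $[0,2t_1)$, and do not mollify for $j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
Choose $0<t_1<T/2$ so that the classical solution with datum $v_0$ exists on $[0,2t_1]$. Continue it from time $2t_1$ by Theorem \ref{thm-known}(i), and call the result $v$. Let $S_0$ be large. Apply Lemma \ref{lem-smooth} with
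\[
F=v\otimes v,\qquad E=\|v_0\|_{L^2}^2+S_0^{-2K},\qquad g=S_0^{-2K}.
\]
To each of the resulting subsolutions, apply the second form of Lemma \ref{lem-reduce}. On $[0,t_1/2]$, every triple obtained in this way equals $(v,0,E)$, and $a=S_0^{-K}$ there.

Split $[0,\infty)$ into unit intervals. For large $S_0$ we may take $S_{\min}=S_0$ on $[0,t_1/2]$, and then \eqref{envelope} gives $S(0)=S_0$. By Corollary \ref{cor-limit} and Remark \ref{rem-glue}, each triple yields a solution in $X([0,\infty))$. All these solutions have the same datum $v_0+h$, where $h$ is a lacunary shear flow and
\[
\|h\|_{C^\gamma}\lesssim\Theta^\gamma(0)=S_0^{\,b\gamma-K(1-\gamma)}.
\]
By \eqref{par2}, $\|h\|_{C^\gamma}<\delta$ for large $S_0$.

Finally, take $s=2^{-j}s_0$, $j\ge1$, and for each $j$ a sufficiently small tolerance at time $T$ in Lemma \ref{lem-reduce}. The solutions are then pairwise distinct at time $T$. The two choices of energy in Lemma \ref{lem-smooth} give the two families.
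\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-wild}]
We use the device of restarting and averaging from \cite{DW,Arm}. Let $E=\|v_0\|_{L^2}^2$. All admissible solutions agree on $[0,T_*]$, by weak continuity.

For each $j\ge1$, choose two admissible solutions $u',u''$ that differ at a time $s_j\in(T_*,T_*+1/j)$. On $[0,s_j]$ put
\[
v^j=\tfrac12(u'+u''),\qquad F^j=\tfrac12(u'\otimes u'+u''\otimes u'').
\]
By strict convexity, $\delta_j:=E-\|v^j(s_j)\|_{L^2}^2>0$. For $t>s_j$, let $v^j$ be an admissible solution with datum $v^j(s_j)$, and let $F^j=v^j\otimes v^j$. Then
\[
v=\sum_j2^{-j}v^j,\qquad F=\sum_j2^{-j}F^j,\qquad g(t)=\sum_j2^{-j}\delta_j1_{\{t>s_j\}}
\]
satisfy the hypotheses of Lemma \ref{lem-smooth} with $t_0=T_*$.

Apply Theorem \ref{thm-h} to the resulting subsolutions, with a tolerance that tends to $0$ as $t\downarrow T_*$. We obtain solutions in $X((T_*,\infty))$ with non-increasing energy. As $t\downarrow T_*$, they converge weakly to $v(T_*)$ and their energy tends to $E$. Joined to the common solution on $[0,T_*]$, they are therefore admissible. If $T_*=0$, weak convergence and convergence of the norms give strong continuity at $t=0$. The two infinite families are obtained as in the previous proof.
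\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{Arm} V. Armegioiu, A converse to the relative energy inequality for incompressible Euler flows, arXiv:2612.45491.

\bibitem{BDS} T. Buckmaster, C. De Lellis and L. Sz\'ekelyhidi, Jr., Dissipative Euler flows with Onsager-critical spatial regularity, Comm. Pure Appl. Math. 69 (2016).

\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi, Jr. and V. Vicol, Onsager's conjecture for admissible weak solutions, Comm. Pure Appl. Math. 72 (2019).

\bibitem{BHP} A. Bulut, M. K. Huynh and S. Palasek, Convex integration above the Onsager exponent for the forced Euler equations, arXiv:2301.00804.

\bibitem{CL} A. Cheskidov and X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, Invent. Math. 229 (2022).

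\bibitem{CZZ} A. Cheskidov, Z. Zeng and D. Zhang, Admissible solutions of the Euler equations, arXiv:2610.22491.

\bibitem{Che} C. Cheverry, Cascade of phases in turbulent flows, Bull. Soc. Math. France 134 (2006).

\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.

\bibitem{Coi} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994).

\bibitem{DRS} S. Daneri, E. Runa and L. Sz\'ekelyhidi, Jr., Non-uniqueness for the Euler equations up to Onsager's critical exponent, Ann. PDE 7 (2021).

\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi, Jr., Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 224 (2017).

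\bibitem{DLS10} C. De Lellis and L. Sz\'ekelyhidi, Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{DLS13} C. De Lellis and L. Sz\'ekelyhidi, Jr., Dissipative continuous Euler flows, Invent. Math. 193 (2013).

\bibitem{DW} Demmel and Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.

\bibitem{DH} L. De Rosa and S. Haffter, Dimension of the singular set of wild H\"older solutions of the incompressible Euler equations, Nonlinearity 35 (2022).

\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, Invent. Math. 238 (2024).

\bibitem{GXZ} M. Guo, S. Xiong and C. Zhao, Instantaneous loss of global H\"older regularity for the two-dimensional Euler equations, arXiv:2612.46522.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.

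\bibitem{Isett} P. Isett, A proof of Onsager's conjecture, Ann. of Math. 188 (2018).

\bibitem{Kal} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, Ark. Mat. 16 (1978).

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models}, Oxford University Press, 1996.

\end{thebibliography}

\end{document}
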